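\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage[top=30mm,bottom=20mm,left=20mm,right=20mm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\mind}{\overline{\operatorname{ind}}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Fractional Delaunay surfaces with many necks]{Subharmonic bifurcation of Delaunay surfaces\\ for the fractional mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
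By a theorem of Delaunay, an embedded periodic surface of revolution of constant mean curvature is a cylinder or has exactly one neck in its minimal period. We prove that this is false for the fractional mean curvature in $\R^3$, for every order $\alpha\in(0,1)$. For each large prime $N$ we construct smooth, connected, embedded surfaces of revolution of constant fractional mean curvature whose minimal period contains at least $N$ necks. The result holds in any dimension in which an explicit integral, describing the stability of a cone, is negative. The surfaces bifurcate from nonlocal unduloids. To find them we show that the Morse index per period of an unduloid blows up when its neck closes, and that the Jacobi operator of an unduloid has no flat band at zero. The latter fact follows from a monodromy argument which exploits the power tail of the kernel.
\end{abstract}

\maketitle

\section{Introduction}
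This article concerns unbounded sets of constant nonlocal mean curvature that are invariant under rotations about a line. We ask whether they obey the classical Delaunay Theorem. Let $d\geq2$, $\alpha\in(0,1)$ and $j(x)=|x|^{-d-\alpha}$. The fractional mean curvature of a set $E\subset\R^d$ at a point $x$ where its boundary is smooth is
\begin{equation}\label{eq:H}
H(x,E)=\lim_{r\downarrow0}\int_{B_r(x)^c}\widetilde\chi_E(y)\,j(x-y)\,\ud y,\qquad \widetilde\chi_E=\chi_{E^c}-\chi_E .
\end{equation}
We write $x=(t,z)\in\R\times\R^{d-1}$ and denote by $\Sp$ the unit sphere of $\R^{d-1}$, which consists of two points if $d=2$. We fix $\beta\in(\alpha,1)$. A \emph{profile} is a function $u$ with finite $C^{1,\beta}(\R)$ norm and $\inf u>0$. It generates the connected set
\begin{equation}\label{eq:Eu}
E_u=\{(t,z):\,|z|<u(t)\},
\end{equation}
whose curvature at height $t$ is denoted by $H[u](t)$. The local minima of $u$ are called \emph{necks}; two of them count as different if $u$ is not constant between them. A profile of constant curvature is an \emph{unduloid} with half-period $L$ if it is even, $2L$-periodic, non-constant, and non-decreasing on $[0,L]$. An unduloid thus has one neck per period.

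For the classical mean curvature, the Delaunay Theorem \cite{Delaunay,Hsiang} implies that every profile of constant curvature is constant or a translate of an unduloid. Our main result shows that the fractional mean curvature behaves differently. To state it we recall from \cite[Theorem 3]{DPW} that there is exactly one $\theta\in(0,\pi/2)$ for which the cone $\{|z|<|t|\tan\theta\}$ has zero curvature away from its vertex. We put $\mu=(d-2-\alpha)/2$ and consider the condition
\begin{equation}\label{eq:unstable}
\Lambda:=\sum_{\pm}\int_\R\int_\Sp\frac{\omega_1\cosh(\mu v)-1}{(\cosh v\mp\cos^2\theta-\omega_1\sin^2\theta)^{(d+\alpha)/2}}\,\ud\omega\,\ud v<0 .
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that \eqref{eq:unstable} holds, which is the case for all $\alpha\in(0,1)$ if $d=3$ or $d=4$. Then for every sufficiently large prime $N$ there are infinitely many pairwise non-similar sets $E_u$ of constant fractional mean curvature such that $u$ is smooth, positive, periodic, and has at least $N$ necks in its minimal period.
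\end{theorem}

Up to a positive factor, $\Lambda$ is the quantity which decides the stability of the cone in \cite{DPW}; see \cite[(2.7)--(2.9)]{GQWZ}. We verify \eqref{eq:unstable} for $d=3,4$ in Proposition \ref{prop:34}. According to the recent classification \cite[Theorem 1]{GQWZ}, it holds precisely when $3\leq d\leq6$, or $d=2$ and $\alpha$ is below a threshold close to $0.917$, or $d=7$ and $\alpha$ is above another threshold. Theorem \ref{thm:main} therefore covers all these cases.

The new surfaces accumulate at uncountably many unduloids, as the following more precise statement shows.

\begin{theorem}\label{thm:bif}
Suppose that \eqref{eq:unstable} holds. There is a continuous curve $(u_s)_{s>0}$ of unduloids with half-period $\pi$, which tends to a constant as $s\downarrow0$ and satisfies $\min u_s\to0$ as $s\to\infty$, and there is an unbounded closed subset $\mathcal P$ of $(0,\infty)$ without isolated points, with the following property. If an open interval $I$ meets $\mathcal P$, then for every sufficiently large prime $N$ there is $s\in I$ such that $u_s$ is the limit, in $C^n(\R)$ for every $n$, of profiles of constant curvature with minimal period $2\pi N$.
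\end{theorem}

All surfaces obtained here are periodic. We do not decide whether the kernel $|x|^{-d-\alpha}$ also admits non-periodic profiles of constant curvature, nor whether the Delaunay Theorem holds when \eqref{eq:unstable} fails.

For bounded sets the nonlocal theory agrees with the classical one. The fractional Alexandrov Theorem was proved in \cite{CFSW,CFMN}, and it was extended to general radial monotone kernels in \cite{BF} and in the article of Cygan and Grzywny \cite{CG}, which was our starting point. A kernel with a built-in length scale can easily destroy rigidity: if it has compact support, any arrangement of distant equal balls has constant curvature. The fractional kernel has no such scale, and its known surfaces of revolution have a single neck, or a single component, per period. Unduloids close to a cylinder were constructed in \cite{CFSW} for $d=2$ and in \cite{CFW} for all $d$; see also \cite{Bruera,AB}. Periodic strings of near-spheres were found in \cite{CFW-lattice}, and periodic minimizers under a volume constraint were studied in \cite{DDDV,CCM}. The branches in \cite{CFSW,CFW} are local, and their continuation was proposed as a problem in \cite{CFW}. Our surfaces lie far from the cylinder, so such a continuation is one of the steps below.

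The plan of the proof is borrowed from the work of Buffoni, Dancer and Toland on subharmonic Stokes waves \cite{BDT}, which builds on \cite{Dancer,Plotnikov}. One follows an analytic curve of solutions towards a singular limit, shows that the Morse index is unbounded along it, and converts changes of the index into bifurcations. Two ingredients have to be supplied in our setting. The first is a gradient bound valid for all unduloids. Together with a monotonicity formula, it shows that a thin neck is surrounded by an almost conical region, and this region carries many unstable directions.

The second ingredient is needed because the index might grow only at singular points of the curve, where no bifurcation is guaranteed. This could happen if zero were an eigenvalue of the Jacobi operator for every Floquet parameter $k$. Such flat bands are usually excluded by the method of Thomas \cite{Thomas}, which we do not see how to apply to the present operator. We use instead that the tail of $j$ produces a branch point $|k|^{d-1+\alpha}$ whose coefficient is a semidefinite operator. Continuing halfway around this point leads to a contradiction. This result, Proposition \ref{prop:band}, holds for all $d$ and $\alpha$.

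\section{Linearized curvature formula}
In this section we compute the derivative of the map $u\mapsto H[u]$ and establish its basic properties. The letters $c,C$ denote positive constants which may change from line to line. We write $j(t,\rho)$ for $j(t,z)$ with $|z|=\rho$, we set $e=(1,0,\ldots,0)\in\Sp$, and we use the representation
\begin{equation}\label{eq:heat}
j(x)=c\int_0^\infty e^{-|x|^2/4\sigma}\sigma^{-1-(d+\alpha)/2}\,\ud\sigma .
\end{equation}
For a profile $u$ we introduce the symmetric kernels
\begin{align*}
K(t,t')&=\big(u(t)u(t')\big)^{d-2}\int_\Sp j\big(t-t',|u(t)e-u(t')\omega|\big)\,\ud\omega,\\
W(t,t')&=\big(u(t)u(t')\big)^{d-2}\int_\Sp j\big(t-t',|u(t)e-u(t')\omega|\big)(1-\omega_1)\,\ud\omega .
\end{align*}
Pairing $\omega$ with $-\omega$ shows that $0\leq W\leq K$. The function $V(t)=\int_\R W(t,t')\,\ud t'$ is bounded. The \emph{Jacobi operator} of $u$ is
\[
\cL\phi(t)=\mathrm{p.v.}\int_\R K(t,t')\big(\phi(t)-\phi(t')\big)\,\ud t'-V(t)\phi(t).
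\]

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(i)] The map $H$ is real analytic from the set of profiles into $C^{0,\beta-\alpha}(\R)$, and $u^{d-2}DH[u]=2\cL$.
\item[(ii)] Suppose that $H[u]=h$ is constant, $|u'|\leq M$ and $|h|u^\alpha\leq M$. Then $u$ is smooth, $|u^{(n)}|\leq C(n,M)u^{1-n}$ for $n\geq1$, and $\cL u'=0$.
\item[(iii)] If $u$ is smooth and $T$-periodic, then $\cL\colon C^{1,\beta}\to C^{0,\beta-\alpha}$ is Fredholm of index zero on $T$-periodic functions, and also on even ones if $u$ is even.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $u_\tau=u(\cdot+\tau)$ and $q=|\omega-e|$. The divergence theorem gives, as in \cite[Lemma 2.1]{CFW},
\[
H[u]=\frac2\alpha\int_\R\int_\Sp\frac{u_\tau^{d-2}D^{-(d+\alpha)/2}\,(g_\tau+uq^2/2)}{(\tau^2+q^2)^{(d+\alpha)/2}}\,\ud\omega\,\ud\tau ,
\]
where
\[
g_\tau=u_\tau-u-\tau u_\tau',\qquad D=\frac{\tau^2+(u_\tau-u)^2+uu_\tau q^2}{\tau^2+q^2}.
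\]
For complex $u$ near a given profile we have $\operatorname{Re}D\geq c$. Hence $u_\tau^{d-2}D^{-(d+\alpha)/2}$ is holomorphic in $u$ with values in $C^{0,\beta}$, and it is bounded uniformly in $\tau$ and $\omega$. The term with $uq^2$ is then integrable in $C^{0,\beta}$. Further, $|g_\tau|\leq C|\tau|\min(|\tau|,1)^\beta$, the $\beta$-H\"older seminorm of $g_\tau$ is at most $C|\tau|$, and
\[
\Psi(\tau):=\int_\Sp(\tau^2+q^2)^{-(d+\alpha)/2}\,\ud\omega\leq C|\tau|^{-2-\alpha}.
\]
So the term with $g_\tau$ is bounded, and its increment over a distance $\delta$ is at most
\[
C\int_\R|\tau|^{-1-\alpha}\min(|\tau|,\delta)^\beta\,\ud\tau\leq C\delta^{\beta-\alpha}.
\]
Thus $H$ is locally bounded in $C^{0,\beta-\alpha}$ and holomorphic at each $t$, which implies analyticity.

To find the derivative, first replace $j$ by $(\varepsilon^2+|x|^2)^{-(d+\alpha)/2}$. Varying the set contributes $-2\int K\phi(t')\,\ud t'$ to $u^{d-2}DH[u]\phi$. Moving the point contributes $2\phi(t)\int(K-W)\,\ud t'$, by the divergence theorem. The kernels $K(t,t\pm\tau)$ are $O(|\tau|^{-2-\alpha})$ and differ by $O(|\tau|^{\beta-2-\alpha})$, uniformly in $\varepsilon$ and locally uniformly in $u$. We may therefore let $\varepsilon\downarrow0$ by dominated convergence.

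(ii) Rescale so that $u(t_0)=1$. In a ball of radius $c(M)$ about $(t_0,e)$, the set $E_u$ coincides with the subgraph, in the direction $e$, of a Lipschitz function on $\R^{d-1}$. In a smaller ball the curvatures of the two sets differ by a smooth function of $x\in\R^d$ with bounded derivatives. By a theorem of Fall \cite[Section 1.1]{Fall}, a Lipschitz graph whose curvature is Lipschitz, respectively $C^{n,\delta}$, is of class $C^2$, respectively $C^{n+1,\delta}$, with interior estimates. Iteration gives the bounds. Differentiating $H[u_\tau]=h$ in $\tau$ gives $\cL u'=0$.

(iii) We have $K(t,t+\tau)=(uu_\tau)^{(d-4-\alpha)/2}\Psi(|\tau|b(t,\tau))$ with $b$ smooth and positive. As $\tau\downarrow0$ we have $\Psi(\tau)=c\tau^{-2-\alpha}(1+O(\tau))$, and this expansion may be differentiated once. Hence
\begin{equation}\label{eq:expand}
K(t,t+\tau)=a(t)|\tau|^{-2-\alpha}+R(t,\tau),\qquad |R|+|\partial_tR|\leq C|\tau|^{-1-\alpha}(1+|\tau|)^{-1},
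\end{equation}
with $a$ smooth and positive. Moreover $V\in C^1$. Thus $\cL$ differs from $ca(t)\big((-\partial_t^2)^{(1+\alpha)/2}+1\big)$, which is an isomorphism, by an operator bounded from $C^{1,\beta}$ to $C^{0,\beta}$. The latter is compact into $C^{0,\beta-\alpha}$.
\end{proof}

For a $T$-periodic profile the operator $\cL$ is associated with the form
\begin{equation}\label{eq:Q}
Q(\phi)=\frac12\int_0^T\!\!\int_\R K(t,t')|\phi(t)-\phi(t')|^2\,\ud t'\,\ud t-\int_0^TV|\phi|^2\,\ud t .
\end{equation}
On $T$-periodic functions in $H^{(1+\alpha)/2}$ this form is bounded, and coercive up to the $L^2$ norm, so the spectrum is discrete. If two profiles are close in $C^1$, the ratios of their kernels $K$, and of their kernels $W$, are uniformly close to one. By the min-max principle the eigenvalues therefore depend continuously on $u$. For smooth $u$ the eigenfunctions belong to $C^{1,\beta}$: a weak eigenspace annihilates the range in H\"older spaces, so by (iii) it is no larger than the classical one.

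For a cylinder $u\equiv r$ we have
\begin{equation}\label{eq:cyl}
\cL e^{i\xi t}=r^{d-3-\alpha}\mathfrak m(r\xi)e^{i\xi t},\qquad
\mathfrak m(\xi)=\int_\R\int_\Sp\frac{\omega_1-\cos\xi\tau}{(\tau^2+q^2)^{(d+\alpha)/2}}\,\ud\omega\,\ud\tau .
\end{equation}
Clearly $\mathfrak m(0)<0$. By \eqref{eq:heat}, $\mathfrak m(\xi)-\mathfrak m(0)$ is a positive mixture, of infinite total mass, of the functions $1-e^{-\sigma\xi^2}$. So $\mathfrak m'>0$ on $(0,\infty)$ and $\mathfrak m$ has exactly one positive zero, which we call $r_*$.

\begin{lemma}\label{lem:odd}
Let $u$ be a smooth, even, $2L$-periodic profile. The lowest eigenvalue of $\cL$ on odd $2L$-periodic functions is simple, and its eigenfunction does not change sign in $(0,L)$. If $u$ is an unduloid with half-period $L$, then this eigenvalue is zero, $u'>0$ in $(0,L)$, and
\begin{equation}\label{eq:moment}
\int_\R K(0,t)\,t\,u'(t)\,\ud t>0 .
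\end{equation}
\end{lemma}

\begin{proof}
The periodic heat kernel $\vartheta(t)=\sum_ne^{-(t+2nL)^2/4\sigma}$ is even and strictly decreasing on $(0,L)$. Hence $\vartheta(t-t')>\vartheta(t+t')$ for $t,t'\in(0,L)$, and \eqref{eq:heat} shows that for such $t\neq t'$
\[
K^{\rm odd}(t,t'):=\sum_{n\in\Z}\big(K(t,t'+2nL)-K(t,-t'+2nL)\big)>0 .
\]
Let $\phi$ be odd, and let $\phi^\pm$ be the odd periodic extensions of its positive and negative parts on $(0,L)$. Then
\[
Q(\phi)-Q(\phi^++\phi^-)=8\int_0^L\!\!\int_0^LK^{\rm odd}(t,t')\phi^+(t)\phi^-(t')\,\ud t\,\ud t'.
\]
So no lowest eigenfunction changes sign in $(0,L)$. In particular none is orthogonal to $\sin(\pi t/L)$, which proves simplicity.

Let $u$ be an unduloid. If $u'(t_0)=0$ with $t_0\in(0,L)$, then $\cL u'(t_0)=-\int_0^LK^{\rm odd}(t_0,t)u'(t)\,\ud t<0$, contrary to Lemma \ref{lem:basic}. Thus $u'>0$ in $(0,L)$, and $u'$ must be the lowest eigenfunction. Finally, $\sum_n(t+2nL)e^{-(t+2nL)^2/4\sigma}=-2\sigma\vartheta'(t)>0$ on $(0,L)$. This gives $\sum_n(t+2nL)K(0,t+2nL)>0$ there, and \eqref{eq:moment} follows.
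\end{proof}

\section{Absence of flat bands}
In this section $u$ is an unduloid with half-period $\pi$. Let $\cH$ be the space of complex $2\pi$-periodic functions in $H^{(1+\alpha)/2}$. For $k\in\R$ we define the Floquet operator $\cL(k)\colon\cH\to\cH^*$ by
\[
\cL(k)\psi=e^{-ikt}\cL(e^{ikt}\psi).
\]
Its quadratic form is $Q(e^{ikt}\psi)$, with $T=2\pi$ in \eqref{eq:Q}. It is Hermitian and Fredholm of index zero. It is conjugate to $\cL(k+1)$ through multiplication by $e^{it}$, and to $\cL(-k)$ through the reflection $t\mapsto-t$. We denote by $\ind(u,k)$ the number of its negative eigenvalues, and we define the \emph{mean index}
\[
\mind(u)=\int_0^1\ind(u,k)\,\ud k .
\]
We first isolate the singularity of $\cL(k)$ at $k=0$. Put
\[
\gamma=d-1+\alpha,\qquad \mathcal I(x)=\int_\Sp e^{x\omega_1}\,\ud\omega .
\]

\begin{lemma}\label{lem:branch}
The map $k\mapsto\cL(k)$ is real analytic on $(0,1)$. For real $k$ near zero,
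\begin{equation}\label{eq:branch}
\cL(k)=\cA(k)+c_*|k|^\gamma\cB(k),
\end{equation}
where $c_*\in\R\setminus\{0\}$, and the families $\cA,\cB$ are holomorphic near $0$ and Hermitian for real $k$. Moreover, for real $k$,
\begin{equation}\label{eq:B}
\langle\cB(k)\psi,\psi\rangle=\int_{\{\xi\in\R^{d-1}:\,|\xi|<1\}}\Big|\int_0^{2\pi}\psi\,u^{d-2}\,\mathcal I\big(k|\xi|u\big)\,\ud t\Big|^2(1-|\xi|^2)^{\alpha/2}\,\ud\xi .
\end{equation}
\end{lemma}

\begin{proof}
Write $\tau=t'-t$, and split $K=K^0+K^1$ according to $\sigma<1$ and $\sigma>1$ in \eqref{eq:heat}. The contribution of $K^0$ to the sesquilinear form of $\cL(k)$ is
\[
\frac12\int_0^{2\pi}\!\!\int_\R K^0(t,t')\big(\psi(t)-e^{ik\tau}\psi(t')\big)\big(\overline{\varphi(t)}-e^{-ik\tau}\overline{\varphi(t')}\big)\,\ud t'\,\ud t .
\]
It is entire in $k$, because $K^0\leq K$ and $K^0$ has Gaussian decay. The kernel $K^1$ contributes a multiplication operator independent of $k$, minus the integral operator on $(0,2\pi)$ with kernel $\sum_nK^1(t,t'+2\pi n)e^{ik(\tau+2\pi n)}$. By Poisson summation this kernel equals
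\begin{equation}\label{eq:poisson}
c\,\big(u(t)u(t')\big)^{d-2}\sum_{m\in\Z}e^{im\tau}\int_\Sp J\big(m-k,|u(t)e-u(t')\omega|\big)\,\ud\omega,
\end{equation}
where
\[
J(k,\rho)=\int_1^\infty e^{-\sigma k^2-\rho^2/4\sigma}\sigma^{-1-\gamma/2}\,\ud\sigma .
\]
On $\{\operatorname{Re}k^2>0\}$ the function $J$ is holomorphic and bounded by $Ce^{-\operatorname{Re}k^2}$. This proves analyticity on $(0,1)$. It also shows that near $k=0$ only the term $m=0$ can fail to be analytic.

For non-integer $a>0$ and real $k$ we have
\[
\int_1^\infty e^{-\sigma k^2}\sigma^{-1-a}\,\ud\sigma=\Gamma(-a)|k|^{2a}+\sum_{n\geq0}\frac{(-k^2)^n}{n!\,(a-n)} .
\]
We expand $e^{-\rho^2/4\sigma}$ in a power series and apply this formula with $a=\gamma/2+l$, $l\geq0$. Since $\Gamma(-\gamma/2-l)=(-1)^l\Gamma(-\gamma/2)/(1+\gamma/2)_l$, we find that $J(k,\rho)$ is the sum of an entire function of $k$ and of
\[
\Gamma(-\gamma/2)|k|^\gamma\sum_{l\geq0}\frac{(k^2\rho^2/4)^l}{l!\,(1+\gamma/2)_l}
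=c\,\Gamma(-\gamma/2)|k|^\gamma\int_{|\xi|<1}e^{k\xi\cdot z}(1-|\xi|^2)^{\alpha/2}\,\ud\xi .
\]
Here $z\in\R^{d-1}$ is any vector of length $\rho$, and the equality is Poisson's integral for the modified Bessel function of order $\gamma/2$. In \eqref{eq:poisson} we may replace $e$ by any $\omega'\in\Sp$ and average over $\omega'$. With $z=u(t)\omega'-u(t')\omega$, the integral of $e^{k\xi\cdot z}$ over $\omega$ and $\omega'$ equals $\mathcal I(k|\xi|u(t))\,\mathcal I(k|\xi|u(t'))$. This yields \eqref{eq:branch} and \eqref{eq:B}.
\end{proof}

\begin{proposition}\label{prop:band}
For every unduloid $u$ with half-period $\pi$, the operator $\cL(k)$ is invertible for all but finitely many $k\in[0,1]$. Consequently $\ind(u,\cdot)$ is a step function, and $\mind$ is continuous on the set of such unduloids with the $C^{1,\beta}$ topology.
\end{proposition}

\begin{proof}
Suppose that there are infinitely many exceptional $k$. If they accumulate inside $(0,1)$, then all $k\in(0,1)$ are exceptional, by the analytic Fredholm theorem. In view of the symmetry $k\mapsto1-k$, in every case there are exceptional $k_n\downarrow0$.

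\medskip
\textit{Step 1: continuation around the branch point.}
The operator $\cA(0)=\cL(0)$ is Fredholm of index zero. Taking the determinant of a Schur complement, we obtain a function $f$, holomorphic near $(0,0)$, such that $\cA(k)+\zeta\cB(k)$ has a kernel if and only if $f(k,\zeta)=0$. For small $k>0$,
\[
f(k,c_*k^\gamma)=\sum_{l,m\geq0}f_{lm}c_*^m\,k^{l+\gamma m}
\]
is an absolutely convergent series with only finitely many exponents below any bound. It vanishes at the points $k_n$. Hence, after terms with equal exponents are collected, all coefficients vanish. The series therefore also vanishes when $k^{l+\gamma m}$ is replaced by $(e^{i\pi}k)^{l+\gamma m}$. In other words, $f(-k,c_*e^{i\pi\gamma}k^\gamma)=0$. So for each small $k>0$ there is $\psi_k$ with $\|\psi_k\|_\cH=1$ and
\[
\cA(-k)\psi_k+c_*e^{i\pi\gamma}k^\gamma\,\cB(-k)\psi_k=0 .
\]
We test this equation with $\psi_k$ and take the imaginary part. As $\sin\pi\gamma\neq0$, we obtain $\langle\cB(-k)\psi_k,\psi_k\rangle=0$. Since $\cB(-k)$ is semidefinite, $\cB(-k)\psi_k=0$, and thus $\cL(-k)\psi_k=0$.

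\medskip
\textit{Step 2: $\psi_k$ is odd.}
By \eqref{eq:B} we have $\int_0^{2\pi}\psi_ku^{d-2}\mathcal I(xu)\,\ud t=0$ for $0<x<k$. All even Taylor coefficients of $\mathcal I$ are positive, so
\[
\int_0^{2\pi}\psi_k\,u^{d-2+2l}\,\ud t=0,\qquad l=0,1,2,\ldots
\]
The function $u^2$ is even and strictly increasing on $[0,\pi]$. By the Weierstrass theorem the even part of $\psi_k$ vanishes. Reflecting the equation $\cL(-k)\psi_k=0$, we see that also $\cL(k)\psi_k=0$.

\medskip
\textit{Step 3: the limit $k\downarrow0$.}
We have $\cL(0)\psi_k\to0$. By the Fredholm property, along a sequence $\psi_k$ converges in $\cH$ to a non-zero odd element of $\ker\cL(0)$. By Lemma \ref{lem:odd} the limit is a multiple of $u'$. As $\gamma>1$, the family $\cL(k)$ is differentiable at $0$ in norm. Dividing the identity $(\cL(k)-\cL(-k))\psi_k=0$ by $2k$, we get $\cL'(0)u'=0$. On the other hand,
\[
\cL'(0)u'(t)=-i\ \mathrm{p.v.}\int_\R K(t,t')(t'-t)u'(t')\,\ud t' .
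\]
This function is continuous by \eqref{eq:expand}, and it is non-zero at $t=0$ by \eqref{eq:moment}. We have reached a contradiction.

\medskip
The eigenvalues of $\cL(k)$ are continuous in $(u,k)$. Hence $\ind$ is locally bounded, and it is locally constant where $\cL(k)$ is invertible. The remaining claims follow, the last one by dominated convergence.
\end{proof}

\section{Unduloids with thin necks}
Our goal here is to prove that the mean index blows up when the neck closes. We begin with estimates that hold for every unduloid.

\begin{lemma}\label{lem:apriori}
There is $C=C(d,\alpha)$ such that every unduloid with half-period $\pi$ satisfies
\[
C^{-1}\leq H[u]\leq C,\qquad |u'|\leq C,\qquad C^{-1}t\leq u(t)\leq C\quad\text{for }t\in[0,\pi].
\]
\end{lemma}

\begin{proof}
Let $h_0>0$ be the curvature of the cylinder of radius one. Comparison with cylinders at the extrema of $u$ gives $h_0(\max u)^{-\alpha}\leq H[u]\leq h_0(\min u)^{-\alpha}$. We rescale so that $H[u]=h_0$, and we call the new half-period $L$. Then $u(0)\leq1\leq u(L)$. A ball contained in $E_u$ can be moved in the direction $e$ until it touches $\partial E_u$, so its curvature is at least $h_0$. Hence
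\begin{equation}\label{eq:ball}
\text{every ball contained in $E_u$ has radius at most $C$.}
\end{equation}

\textit{Step 1: $u(t)\geq\kappa\min(t,1)$ on $[0,L]$ for some $\kappa=\kappa(d,\alpha)>0$.}
Otherwise $u(\rho)<\kappa\rho$ for some $\rho\leq\min(L,1)$. The function $u(t)-4\kappa t^2/\rho$ then attains its maximum over $[-\rho,\rho]$ at a point $t_0$ with $|t_0|<\rho/2$. With $r=u(t_0)<\kappa\rho$ we get
\[
r^{-1}u(t_0+r\tau)\leq1+A\tau+B\tau^2\quad\text{for }|\tau|\leq1/(2\kappa),
\]
where $|A|\leq4\kappa$ and $0\leq B\leq4\kappa^2$. As $\kappa\downarrow0$, these outer barriers converge locally smoothly to the cylinder of radius one. For small $\kappa$, comparison at $\tau=0$ gives $r^\alpha h_0\geq h_0/2$, which is incompatible with $r<\kappa$.

\medskip
\textit{Step 2: $|u'|\leq C$.}
Let $p=\max u'$ be attained at $t_0\in(0,L)$, and put $r=u(t_0)$. The equation $\cL u'(t_0)=0$ can be written as
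\begin{equation}\label{eq:max}
S:=\int_\R(K-W)(t_0,t)\big(p-u'(t)\big)\,\ud t=\int_\R W(t_0,t)u'(t)\,\ud t ,
\end{equation}
and the first integrand is non-negative. Let $g(t,z)=j(t-t_0,|z-re|)(1-z_1/|z|)$. By the divergence theorem the second integral equals $-r^{d-2}\int_{E_u}\partial_tg$. Therefore
\begin{equation}\label{eq:upper}
S\leq2r^{d-2}\int_{\R^{d-1}}|z-re|^{-d-\alpha}(1-z_1/|z|)\,\ud z=Cr^{d-3-\alpha}.
\end{equation}
For a lower bound, let $D$ be the distance between the points $(t_0,r)$ and $(t,u(t))$ of the plane. We claim that
\begin{equation}\label{eq:lower}
(K-W)(t_0,t)\geq c(\delta)\,r^{d-2}D^{-2-\alpha}\qquad\text{if }\ \delta r\leq u(t)\leq2r\ \text{ and }\ D\leq2r .
\end{equation}
Indeed, pair $\omega$ with $-\omega$ in the integral defining $K-W$. Every pair contributes a non-negative amount. A pair with $|\omega-e|\leq D/4r$ contributes at least $c(\delta)D^{-d-\alpha}$, and such $\omega$ form a set of measure at least $c(D/r)^{d-2}$.

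We may assume that $p\geq1$. Put $\ell=\min(t_0,L-t_0)$ and suppose that $\ell\leq r/2$. Reflect $t_0$ in the nearer of the points $0$ and $L$. Starting above the reflected point, follow the graph of $u$ towards $t_0$ for arclength $\ell$. On this arc $u'\leq0$, so $(p-u')\,\ud t$ dominates the arclength element. Moreover $|u-r|\leq r/2$ and $D\leq3\ell$ there. By \eqref{eq:lower} we obtain $S\geq cr^{d-2}\ell^{-1-\alpha}$. In view of \eqref{eq:upper}, in all cases $\ell\geq c_1r$ for a constant $c_1\in(0,1/2]$.

Since $u\geq r$ on $[t_0,2L-t_0]$, the set $E_u$ contains a ball of radius $c_1r$. By \eqref{eq:ball}, $r\leq C$. Step 1 now gives $cr\leq u\leq r$ on the interval $[t_0-c_1r/2,\,t_0-c_1r/4]$. The integral of $u'$ over this interval is at most $r$, so \eqref{eq:lower} yields
\[
S\geq cr^{d-4-\alpha}\big(pc_1r/4-r\big).
\]
Comparing with \eqref{eq:upper}, we conclude that $p\leq C$.

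\medskip
\textit{Step 3: $u\leq C$ and $c\leq L\leq C$.}
The first bound follows from Step 2 and \eqref{eq:ball}. It implies that $K(t,t')\leq C|t-t'|^{-2-\alpha}$. By Step 1, $V\geq c$ on $[2,L]$. If $L\geq4$, Lemma \ref{lem:odd} then gives
\[
0\leq Q\big(\sin(\pi t/L)\big)\leq CL^{-\alpha}-cL,
\]
so $L\leq C$. If $L$ is small, then $|u-1|\leq CL\leq1/2$. In this case \eqref{eq:max} gives $S\leq pV(t_0)\leq Cp$, whereas \eqref{eq:lower}, used on $(-L,0)$, gives $S\geq cpL^{-1-\alpha}$. Hence $L\geq c$. Scaling back to half-period $\pi$ completes the proof.
\end{proof}

We next recall the monotonicity formula. For a set $E$, let $w$ be the Caffarelli--Silvestre extension of $\widetilde\chi_E$ to the half-space of points $X=(x,y)$ with $y>0$. It is the convolution of $\widetilde\chi_E$ with the probability density $cy^\alpha(|x|^2+y^2)^{-(d+\alpha)/2}$. If $\partial E$ is smooth and has constant curvature $h$, then
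\begin{equation}\label{eq:mono}
\int_{B_1^+}y^{1-\alpha}\frac{|X\cdot\nabla w|^2}{|X|^{d+2-\alpha}}\,\ud X\leq C\int_{B_1^+}y^{1-\alpha}|\nabla w|^2\,\ud X+C|h| .
\end{equation}
This is the integrated form of the monotonicity formula for sets of prescribed curvature \cite[Section 6]{MSW}; for minimizers it goes back to \cite[Theorem 8.1]{CRS}.

\begin{lemma}\label{lem:cone}
Let $u_n$ be unduloids with half-period $\pi$ such that $u_n(0)\to0$. Along a subsequence there are $\rho_n\to0$ such that $U_n(t)=u_n(\rho_nt)/\rho_n$ converges locally uniformly to $|t|\tan\theta$.
\end{lemma}

\begin{proof}
Let $w_n$ be the extension for $E_{u_n}$, and put $\delta(x)=\operatorname{dist}(x,\partial E_{u_n})$. The convolution formula gives $|\nabla w_n|\leq Cy^{-1}\min(1,(y/\delta)^\alpha)$. By Lemma \ref{lem:apriori}, $\delta(t,z)\geq c\,\big||z|-u_n(t)\big|$. Hence
\[
\int_{B_1^+}y^{1-\alpha}|\nabla w_n|^2\,\ud X\leq C\int_{B_1}\delta^{-\alpha}\,\ud x\leq C ,
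\]
and the left-hand side of \eqref{eq:mono} is bounded uniformly in $n$. For fixed $R$, the number of disjoint annuli $B_{\rho R}\setminus B_{\rho/R}$ with $u_n(0)^{1/2}\leq\rho\leq u_n(0)^{1/4}$ tends to infinity. We can thus choose $\rho_n$ in this range and $R_n\to\infty$ so that the part of this integral over $B^+_{\rho_nR_n}\setminus B_{\rho_n/R_n}$ tends to zero.

By Lemma \ref{lem:apriori}, a subsequence of $U_n$ converges locally uniformly to an even function $U$ with $c|t|\leq U(t)\leq C|t|$. The integral in question is invariant under dilations. By Fatou's lemma the extension for $E_U$ is therefore homogeneous of degree zero, so $E_U$ is a cone. By Lemma \ref{lem:basic}(ii) the convergence is smooth away from $t=0$. Since $H[U_n]=\rho_n^\alpha H[u_n]\to0$, the cone has zero curvature. This determines its aperture.
\end{proof}

\begin{proposition}\label{prop:index}
Suppose that \eqref{eq:unstable} holds. If $u_n$ are unduloids with half-period $\pi$ and $u_n(0)\to0$, then $\min_k\ind(u_n,k)\to\infty$.
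\end{proposition}

\begin{proof}
It suffices to treat a subsequence as in Lemma \ref{lem:cone}. For compactly supported $\phi$ put
\[
Q^u(\phi)=\frac12\iint_{\R^2}\Big(K\,|\phi(t)-\phi(t')|^2-W\big(|\phi(t)|^2+|\phi(t')|^2\big)\Big)\ud t\,\ud t',
\]
where the kernels are those of $u$. We first evaluate this form for $U(t)=|t|\tan\theta$. Let $v=\log|t'/t|$. Then
\[
\big|(t,U(t)e)-(t',U(t')\omega)\big|^2=2|tt'|\cos^{-2}\theta\,\big(\cosh v\mp\cos^2\theta-\omega_1\sin^2\theta\big),
\]
with the upper sign when $tt'>0$. Let $\mathcal K(v,\omega)$ be the sum, over both signs, of the last bracket raised to the power $-(d+\alpha)/2$. We take $\phi(t)=|t|^{-\mu}\eta(\log|t|)$ with real $\eta\in C_c^\infty(\R)$. Since $d-1-(d+\alpha)/2=\mu$, passing to logarithmic variables gives
\begin{align*}
c\,Q^U(\phi)&=\int_\R\int_\Sp\mathcal K(v,\omega)\int_\R\Big(\omega_1e^{\mu v}\eta(x)^2+\omega_1e^{-\mu v}\eta(x+v)^2-2\eta(x)\eta(x+v)\Big)\ud x\,\ud\omega\,\ud v\\
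&=\int_\R\int_\Sp\mathcal K(v,\omega)\,\|\eta(\cdot+v)-\eta\|_2^2\,\ud\omega\,\ud v+2\Lambda\|\eta\|_2^2\ \leq\ C\|\eta'\|_2^2+2\Lambda\|\eta\|_2^2 .
\end{align*}
Let $M\geq1$. As $\Lambda<0$, dilating a fixed $M$-dimensional space of functions $\eta$ produces an $M$-dimensional space $\mathcal V\subset C_c^\infty(\R\setminus\{0\})$ on which $Q^U$ is negative definite. We complexify $\mathcal V$. The functions $U_n$ are uniformly Lipschitz, so $Q^{U_n}\to Q^U$ on $\mathcal V$ by dominated convergence. By scaling, for large $n$ and $\phi_n=\phi(\cdot/\rho_n)$,
\[
Q^{u_n}(\phi_n)\leq-c\rho_n^{d-2-\alpha}\|\phi\|_\infty^2,\qquad\phi\in\mathcal V .
\]
Now put $\Phi=\sum_me^{2\pi ikm}\phi_n(\cdot-2\pi m)$, so that $e^{-ikt}\Phi\in\cH$. The difference $Q(\Phi)-Q^{u_n}(\phi_n)$ consists of the interactions of $\phi_n$ with its translates. The support of $\phi_n$ has length $O(\rho_n)$, and $u_n=O(\rho_n)$ on it. So this difference is $O(\rho_n^{2d-2})\|\phi\|_\infty^2$, uniformly in $k$. As $2d-2>d-2-\alpha$, we obtain $\ind(u_n,k)\geq M$ for all $k$ and all large $n$.
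\end{proof}

\section{Surfaces with many necks}
In this section we prove Theorems \ref{thm:main} and \ref{thm:bif}. We first recall the analytic global bifurcation theorem of Dancer \cite{Dancer}, in the form given in \cite[Theorems 9.1.1 and 9.2.2]{BT}.

\begin{theorem}\label{thm:BT}
Let $X,Y$ be Banach spaces and let $F\colon\R\times X\to Y$ be real analytic with $F(\lambda,0)=0$. Assume that $\partial_xF$ is Fredholm of index zero at each zero of $F$, and that closed bounded sets of zeros are compact. Assume that the Crandall--Rabinowitz conditions hold at $(\lambda_0,0)$, with kernel spanned by $x_*$, and that $\lambda$ is not constant on the local half-branch $x=sx_*+o(s)$, $s>0$. Let $\mathcal C\subset X$ be a closed cone such that
\begin{itemize}
\item[(a)] the local half-branch lies in $\R\times\mathcal C$;
\item[(b)] if $0\neq x\in\mathcal C\cap\ker\partial_xF(\lambda,0)$, then $\lambda=\lambda_0$ and $x$ is a positive multiple of $x_*$;
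\item[(c)] among the zeros with $x\neq0$, those with $x\in\mathcal C$ form a relatively open set.
\end{itemize}
Then the half-branch extends to a continuous curve $(\lambda_s,x_s)_{s>0}$ of zeros, with $x_s\in\mathcal C\setminus\{0\}$ and $|\lambda_s|+\|x_s\|\to\infty$ as $s\to\infty$. The values of $s$ at which $\partial_xF$ is not invertible have no accumulation point. On each interval free of such values, the curve is the graph of an analytic function of $\lambda$.
\end{theorem}

Let $X_N$ be the space of even $2\pi N$-periodic functions in $C^{1,\beta}$, and let $\langle\cdot\rangle$ denote the mean over a period. For a profile $u\in X_N$ and $\lambda\in\R$ we set
\begin{equation}\label{eq:G}
G(u,\lambda)=u^{d-2}\big(H[u]-b\langle u^{d-1}\rangle-a(\lambda)\big),\qquad a(\lambda)=h_0e^{-\alpha\lambda}-be^{(d-1)\lambda}.
\end{equation}
Here $h_0=H[1]$, and $b\in\{0,1\}$ will be chosen so that $\lambda$ is not constant along the local branch. The zeros of $G$ have constant curvature. Since $a'<0$, the only constant zero for a given $\lambda$ is $u=e^\lambda$. By Lemma \ref{lem:basic}, $G$ is analytic with values in $C^{0,\beta-\alpha}$, and $\partial_uG$ is symmetric in $L^2(0,2\pi N)$. At a zero of $G$,
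\begin{equation}\label{eq:DG}
\partial_uG\,\phi=2\cL\phi-b(d-1)u^{d-2}\langle u^{d-2}\phi\rangle .
\end{equation}

\begin{proposition}\label{prop:curve}
For a suitable $b\in\{0,1\}$ there is a continuous curve $(u_s,\lambda_s)_{s>0}$ of zeros of $G$ such that each $u_s$ is an unduloid with half-period $\pi$, $u_s\to r_*$ as $s\downarrow0$, and $u_s(0)\to0$ as $s\to\infty$. Outside a set of values of $s$ without accumulation points, $\partial_uG$ is invertible on $X_1$. On each interval avoiding this set, the curve is the graph of an analytic function of $\lambda$.
\end{proposition}

\begin{proof}
We apply Theorem \ref{thm:BT} to $F(\lambda,x)=G(e^{\lambda+x},\lambda)$ on $\R\times X_1$. The cone $\mathcal C$ consists of the functions that are non-decreasing on $[0,\pi]$. Lemma \ref{lem:basic} provides the Fredholm and compactness hypotheses. By \eqref{eq:cyl} and \eqref{eq:DG}, the kernel of $\partial_xF(\lambda,0)$ is spanned by $\cos nt$ if $ne^\lambda=r_*$ for some $n\geq1$, and it is trivial otherwise. As $\mathfrak m'(r_*)>0$, the Crandall--Rabinowitz conditions hold at $\lambda_0=\log r_*$ with $x_*=-\cos t$. Condition (b) is then clear.

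To check (a) and (c), let $u$ be an unduloid with half-period $\pi$ or the constant $r_*$. By Lemma \ref{lem:odd}, or by \eqref{eq:cyl}, the second eigenvalue of $\cL$ on odd functions is positive. The same is true for every nearby non-constant zero $\tilde u$. Since $\tilde u'$ is odd and annihilated by the Jacobi operator of $\tilde u$, it is the lowest eigenfunction. Thus $\tilde u$ is monotone on $[0,\pi]$. In both situations $\tilde u(\pi)>\tilde u(0)$, so $\tilde u$ is non-decreasing.

If $\lambda$ is not constant on the local half-branch for $b=0$, we take $b=0$. Otherwise the derivative $\dot u_s\neq0$ along this branch lies in $\ker\partial_uG$, so it is orthogonal to the range of $\partial_uG$. The Crandall--Rabinowitz reduction leads to a scalar equation $s\,g(s,\lambda)=0$ with $\partial_\lambda g\neq0$. Hence the full derivative $(\partial_uG,\partial_\lambda G)$ is onto for small $s>0$. It follows that $\partial_\lambda G=-a'(\lambda)u_s^{d-2}$ is not orthogonal to $\dot u_s$. So $\langle u_s^{d-1}\rangle$ varies while $H[u_s]$ is constant. The same profiles form the local branch for $b=1$, now with non-constant $\lambda$, and we take $b=1$.

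Theorem \ref{thm:BT} gives the curve. By Lemma \ref{lem:apriori}, $a(\lambda_s)$ stays in a compact subset of the range of $a$, so $\lambda_s$ is bounded. Hence $\|x_s\|\to\infty$. By Lemmas \ref{lem:apriori} and \ref{lem:basic}(ii), $x_s$ is bounded along any sequence on which $u_s(0)$ is bounded away from zero. Therefore $u_s(0)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bif}]
Let $u_s$ be the curve from Proposition \ref{prop:curve}. By Propositions \ref{prop:band} and \ref{prop:index}, the function $s\mapsto\mind(u_s)$ is continuous and tends to infinity. Let $\mathcal P$ be the set of points that have no neighbourhood on which this function is constant. Then $\mathcal P$ is closed and unbounded, and by continuity it has no isolated points.

Let $I$ be an open interval meeting $\mathcal P$. The points at which $\partial_uG$ is not invertible on $X_1$ are isolated. Using continuity once more, we find an interval $[s_1,s_2]\subset I$ free of such points with
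\begin{equation}\label{eq:differ}
\mind(u_{s_1})\neq\mind(u_{s_2}).
\end{equation}

\textit{Step 1: the Morse index on $X_N$ changes.}
Let $N$ be an odd prime. The complex $2\pi N$-periodic functions split orthogonally into the spaces $e^{int/N}\cH$, $n\in\Z/N\Z$, which are invariant under $\cL$. The reflection $t\mapsto-t$ exchanges the spaces with labels $n$ and $-n$. The last term in \eqref{eq:DG} acts only on the space with $n=0$. Consequently, the number of negative eigenvalues of $\partial_uG(u_s,\lambda_s)$ on $X_N$ equals
\[
\nu_N(s)=\nu_1(s)+\sum_{n=1}^{(N-1)/2}\ind(u_s,n/N),
\]
and $\nu_1$ is constant on $[s_1,s_2]$. By Proposition \ref{prop:band}, the Riemann sums $\nu_N(s_i)/N$ converge to $\mind(u_{s_i})/2$. So \eqref{eq:differ} gives $\nu_N(s_1)\neq\nu_N(s_2)$ for large $N$.

By the same proposition, for a large prime $N$ none of the numbers $n/N$ with $0<n<N$ is exceptional for $u_{s_1}$ or $u_{s_2}$. Thus $\partial_uG$ is invertible on $X_N$ at both endpoints. It depends analytically on $\lambda$ along the arc, so it fails to be invertible at only finitely many points. Across one of them, say $s$, the number $\nu_N$ changes.

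\medskip
\textit{Step 2: bifurcation.}
As $\partial_uG$ is symmetric, $G(\cdot,\lambda)$ is locally an $L^2$ gradient. For such maps a change of the Morse index forces bifurcation \cite{Kielhofer}; we recall the reason. A Lyapunov--Schmidt reduction centred on the curve replaces $G=0$ by $\nabla_\xi f(\xi,\lambda)=0$. Here $\xi$ ranges over the kernel at $s$, the function $f$ is analytic, and $\xi=0$ corresponds to the curve. The Hessian of $f$ at $\xi=0$ is a Schur complement of $\partial_uG$. So it is non-degenerate for $\lambda\neq\lambda_s$ close to $\lambda_s$, and its index differs from $\nu_N$ by a constant. If $\xi=0$ were the only critical point in a fixed ball for all $\lambda$ near $\lambda_s$, its critical groups would not depend on $\lambda$. They do depend on $\lambda$, because the index changes.

We thus obtain zeros $(v_n,\lambda^{(n)})\to(u_s,\lambda_s)$ of $G$ in $X_N\times\R$ which do not lie on the arc. By Lemma \ref{lem:basic}(ii), all derivatives of $v_n$ converge uniformly.

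\medskip
\textit{Step 3: the minimal period.}
Since $\partial_uG(u_s,\lambda_s)$ is invertible on $X_1$, the implicit function theorem shows that $v_n\notin X_1$ for large $n$. So the minimal period of $v_n$ is $2\pi N/m_n$ with an integer $m_n\neq N$. The numbers $m_n$ are bounded, because the limit $u_s$ is not constant. If a value $m$ occurs infinitely often, then $2\pi N/m$ is a period of $u_s$, whose minimal period is $2\pi$. Hence $m$ divides $N$, and $m=1$ as $N$ is prime.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an open interval meeting $\mathcal P$ and a sufficiently large prime $N$. Let $v_n\to u_s$ be the profiles given by Theorem \ref{thm:bif}. For large $n$ and every $l\in\Z$ we have $v_n(2\pi l)<v_n(2\pi l\pm\pi)$. So $v_n$ has a neck in each interval $(2\pi l-\pi,2\pi l+\pi)$, and therefore at least $N$ necks in its minimal period $2\pi N$.

Two sets $E_{v_n}$ have the same minimal period, so they are similar only if their profiles are translates of each other. An even periodic function has at most two even translates, and the sequence $v_n$ takes infinitely many values. Hence there are infinitely many similarity classes. The assertion about $d=3,4$ is proved below.
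\end{proof}

It remains to check our condition in the lowest dimensions.

\begin{proposition}\label{prop:34}
If $d\in\{3,4\}$, then \eqref{eq:unstable} holds for every $\alpha\in(0,1)$.
\end{proposition}

\begin{proof}
We insert into \eqref{eq:unstable} the formula $x^{-(d+\alpha)/2}=c\int_0^\infty e^{-\sigma x}\sigma^{(d+\alpha)/2-1}\,\ud\sigma$. For fixed $\sigma>0$ put $y=\sigma\sin^2\theta$. Let $\mathbb E$ denote expectation with respect to the probability measure on $\Sp\times\R$ with density proportional to $e^{y\omega_1}e^{-\sigma\cosh v}$. Since $|\mu|\leq1$, it suffices to prove that $AB<1$, where $A=\mathbb E\,\omega_1>0$ and $B=\mathbb E\cosh v$. Integration by parts on $\Sp$ and on $\R$ gives
\[
y\,\mathbb E(1-\omega_1^2)=(d-2)A,\qquad \sigma\,\mathbb E(\cosh^2v-1)=B .
\]
By Jensen's inequality, and because $d\geq3$ and $y\leq\sigma$, these identities imply
\[
A^2+A/\sigma\leq1<B^{-2}+B^{-1}/\sigma .
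\]
Hence $A<B^{-1}$.
\end{proof}

\end{document}
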